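\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\der}{\mathrm{der}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
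\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rema}[subsubsection]{Remark}
\newtheorem{nota}[subsubsection]{Notation}
\numberwithin{equation}{subsubsection}

\begin{document}

\title[Monodromy groups and their local parameters]{The monodromy groups of compatible systems and their Weil--Deligne parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the work of Chin, D'Addezio and Drinfeld, the monodromy group of a semi-simple compatible system on a smooth variety over a finite field is independent of the place $\lambda$. We prove that this remains true for the group together with all its local parameters. A single isomorphism between two monodromy groups matches, up to conjugation by the neutral component, the Frobenius semi-simple Weil--Deligne parameters at all points with values in local fields. There is no restriction on the group, the ramification, the dimension or the characteristic, and overconvergent $F$-isocrystals are included.
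\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $(X_0,x)$ be a smooth geometrically connected pointed variety over a finite field $\Fq$ of characteristic $p$. As in \cite{DA}, a \textit{coefficient object} is a Weil lisse sheaf or an overconvergent $F$-isocrystal. Let $E$ be a number field and $\{\calE_{\lambda,0}\}_{\lambda\in\Sigma}$ a semi-simple $E$-compatible system, where $\Sigma$ contains the finite places prime to $p$ and may contain places above $p$. Extending a theorem of Chin \cite{Chi}, D'Addezio proved that, once $E$ is enlarged, the neutral components of the monodromy groups $G(\calE_{\lambda,0},x)$ and their tautological representations come from one split reductive group over $E$ and one representation \cite[Theorem 1.2.1]{DA}. Drinfeld compared the entire groups over algebraically closed fields, in a way that respects the Frobenius classes at closed points \cite{Dri}.

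These theorems do not say how the ramification sits inside the group. A point $z$ of $X_0$ with values in a local field $K$, for instance a punctured neighbourhood of a point at infinity of a curve, gives a Weil--Deligne parameter $\WD_z(\calE_{\lambda,0})$ with values in the monodromy group. On a curve, its composition with a linear representation is independent of $\lambda$, by results of Deligne and Abe. This does not determine the parameter. In groups such as $\mathrm{SO}_8$ or $E_8$, two homomorphisms from a finite group can be conjugate element by element without being conjugate \cite{Lar}.

\subsection{Main results}
We show that the local parameters themselves are independent of $\lambda$. The precise definitions are in \S\ref{wd:ss}. All parameters are Frobenius semi-simple, and reductive groups may be disconnected.

\begin{theo}\label{main:t}
Let $\{\calE_{\lambda,0}\}_{\lambda\in\Sigma}$ be a semi-simple $E$-compatible system over $X_0$. After a finite extension of $E$, there exist a reductive group $G$ over $E$ with split neutral component, a faithful representation $\rho$ of $G$ and, for every local point $z$ of $X_0$, a Weil--Deligne parameter $\WD_z$ with values in $G_{\overline E}$, with the following property. For every $\lambda\in\Sigma$ and every $E$-embedding $\overline E\hookrightarrow\overline{E}_\lambda$, there is an isomorphism
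$$\varphi_\lambda:G_{\overline E_\lambda}\iso G(\calE_{\lambda,0},x)_{\overline E_\lambda}$$
such that:
\begin{itemize}
\item[(i)] $\varphi_\lambda$ identifies $\rho$ with the tautological representation;
\item[(ii)] the restriction of $\varphi_\lambda$ to the neutral components is defined over $E_\lambda$;
\item[(iii)] for every local point $z$, the parameters $\varphi_\lambda(\WD_z)$ and $\WD_z(\calE_{\lambda,0})$ are conjugate under $G(\calE_{\lambda,0},x)^\circ(\overline E_\lambda)$.
\end{itemize}
\end{theo}

On neutral components, (i) and (ii) are D'Addezio's theorem. The new assertion is (iii), where $\varphi_\lambda$ does not depend on $z$. It also applies to Drinfeld's canonical isomorphism.

\begin{coro}\label{drinfeld:c}
Let $\lambda,\lambda'$ be finite places of $\overline\Q$, prime to $p$ if $\dim X_0>1$. Drinfeld's isomorphism between the $\lambda$-adic and the $\lambda'$-adic pro-semi-simple completions of the fundamental group of $X_0$ matches the parameters at all local points, up to conjugation by the neutral component, in every quotient of finite type.
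\end{coro}

Thus, for any reductive group $H$, an $H$-local system with semi-simple monodromy group has the same $H$-valued local parameters as its companions. For curves, this was proposed by Xu and Yi \cite[Remark 5.1.12]{XY}.

To prove the theorem we reduce to the cohomology of a smooth projective family over a curve, using L.~Lafforgue's theorem. The group and its parameters are then determined by certain invariants of tuples of elements of local Weil groups. We show that these invariants belong to a ring $\calR\subseteq\prod_\ell\Q_\ell$ of intersection numbers of motivated classes. By the rigidity of reductive groups, each invariant takes finitely many values as $\ell$ varies. A computation of discriminants shows that $\calR$ has no zero divisors, and this forces each invariant to be constant.

We prove nothing about the unipotent parts of the Frobenius elements, and the conjugacy in (iii) is obtained only over $\overline E_\lambda$.

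\subsection{Relations with previous works}
Hui constructed a common form of the neutral components without enlarging $E$ \cite{Hui}, and Kedlaya constructed crystalline companions in every dimension \cite{Ke3}. For linear representations, the independence of the local parameters is in \cite[Th\'eor\`eme 9.8]{De1}, \cite{Abe} and \cite{CL}. As noted in \cite{XY}, this settles the case of the groups that are \textit{acceptable} in the sense of Larsen. Kisin and Zhou proved an analogue of (iii) for semi-stable abelian varieties over number fields \cite{KZ}, where inertia acts unipotently. Scholze proved the independence of $\ell$ of the semi-simple parameters attached to representations of reductive groups over local fields \cite{Sch}. We make no automorphy assumption on the $G$-valued system.

Several tools are borrowed. Motivated classes, their calculus through $\sltwo$, and the idea that the fixed part of a family is motivated are due to Andr\'e \cite{And}. Invariants of tuples are used to recover parameters in V.~Lafforgue's work \cite{VLa}. The relation between Frobenius and discriminants is classical, see \cite{EJ}, and quadratic forms on cycles are compared across all primes in \cite{Anc}. Lemma \ref{smoothing:l} is a variant of Kleiman's smoothing of cycles \cite{Kle}. The Laplacian of the appendix comes from \cite{GN}, and hyperplane sections are used in a related way in \cite{Sai}. The $\ell$-adic half of Lemma \ref{constancy:l} is Kisin's argument \cite{Kis}.

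\subsection{The structure of the article}
In \S\ref{notation:s} we state the known results that we use. In \S\ref{motivated:s} we prove that $\calR$ is a domain and we construct motivated classes from degenerate fibres. In \S\ref{independence:s} we prove the main results, first for curves and then in general. The appendix contains the linear algebra.

\section{Notation and conventions}\label{notation:s}

\subsection{Coefficient objects}\label{coef:ss}
The prime $\ell$ may be equal to $p$, and $\F$ is an algebraic closure of $\Fq$. A \textit{complex coefficient object} is a $\Qlbar$-coefficient object together with an isomorphism $\iota:\Qlbar\iso\C$. We use $\iota$ to view its fibres and monodromy groups over $\C$. Two such objects are \textit{compatible} if they have the same Frobenius characteristic polynomials. We write $\calE_0^{(a)}$ for the constant twist by $a$.

\subsubsection{}\label{companions:p}
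We use the following facts, collected in \cite[\S\S3.4--3.7]{DA}. A semi-simple object is a sum of twists of irreducible objects with finite order determinant. Each of the latter has a compatible irreducible object for every $(\ell,\iota)$ with $\ell\neq p$, which is an \'etale lisse sheaf. On a curve it also has one for $\ell=p$. For fixed $(\ell,\iota)$, compatible semi-simple objects are isomorphic. Pure objects are geometrically semi-simple. Compatible geometrically semi-simple objects have spaces of geometric global sections of the same dimension.

We also use three theorems of D'Addezio. In a semi-simple compatible system, the neutral component and its tautological representation are independent of $\lambda$, and split after a finite extension of $E$ \cite[Theorem 1.2.1]{DA}. The arithmetic and geometric groups of components are independent of $\lambda$ as quotients of the \'etale fundamental groups \cite[Theorem 1.2.4]{DA}. If an inverse image preserves the monodromy group of a geometrically semi-simple object, it does so for every compatible one \cite[Theorem 1.2.5]{DA}.

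\subsubsection{}\label{groups:p}
Let $\calE_0$ be geometrically semi-simple, with monodromy group $G$. By \cite[\S\S3.2--3.4]{DA}, the derived group $G^{\der}$ of $G^\circ$ is semi-simple and is the neutral component of the geometric monodromy group. The quotient of $G$ by the geometric group is commutative, and any Frobenius generates a Zariski-dense subgroup of an open subgroup of this quotient. This has three consequences.
\begin{itemize}
\item[(a)] $G$ is the product of a central unipotent group and of the monodromy group $G^{\red}$ of the semi-simplification.
\item[(b)] $G^\circ$ is generated by $G^{\der}$ and a central subgroup of $G$. Hence conjugacy under $G^\circ$ and under $G^{\der}$ agree.
\item[(c)] $G^{\red}$ is generated, as an algebraic group, by $G^{\der}$ and the semi-simple parts of the Frobenii. Here one applies Chebotarev's theorem to $\pi_0(G)$.
\end{itemize}
Restriction to a dense open does not change $G$; for isocrystals see \cite[\S5]{Ke2}.

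\subsection{Weil--Deligne parameters}\label{wd:ss}

\subsubsection{}
Fix a universal cover of $(X_0,x)$. A \textit{local point} is a morphism $z:\Spec K\to X_0$, with $K$ a local field, together with a lift of $\Spec\overline K$ to the universal cover. We call the lift the \textit{marking}.

The local monodromy theorem gives a fibre functor $\omega_z$ on coefficient objects, with an action of the Weil group $W_K$ and a nilpotent derivation $N$. See \cite[\S8]{De1} for $\ell\ne p$. For $\ell=p$ one pulls back to the Robba ring and applies \cite[\S3]{Mar}. Choose an isomorphism $\omega_z\simeq\omega_x$ on $\langle\calE_0\rangle$ which on finite objects is the one given by the marking. After Frobenius semi-simplification we obtain a pair
$$\WD_z(\calE_0)=(r:W_K\to G,\ N\in\operatorname{Lie}G).$$
It is well defined up to $G^\circ$-conjugacy, and it depends on the marking only through the cover with group $\pi_0(G)$.

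\subsubsection{}\label{sl2:p}
Suppose that $\calE_0$ is geometrically semi-simple. By the Jacobson--Morozov theorem, $(r,N)$ is equivalent to a homomorphism $\phi_z:W_K\times\SL_2\to G^{\red}$, unique up to $G^\circ$-conjugacy, such that
$$r(w)=\phi_z\big(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\big)$$
and $N$ is the image of the standard nilpotent element; see \cite[Proposition 2.2]{GR}. Its image has reductive Zariski closure, and $\phi_z(\SL_2)\subseteq G^{\der}$. In every representation the $\SL_2$-invariants are identified with
$$P:=\Ker N/(\Ker N\cap\Img N),$$
and $\phi_z(w):=\phi_z(w,1)$ acts on them as $r(w)$.

\begin{lemm}\label{finite:l}
Let $G\subseteq\GL(V)$ be a complex reductive group. Up to $G^\circ$-conjugacy, there are finitely many parameters $(r,N)$ in $G$ for which the representation $r$ on $V$ has a given isomorphism class.
\end{lemm}
\begin{proof}
There are finitely many possibilities for the representation of $W_K\times\SL_2$ on $V$. The homomorphism $\phi$ is determined by its values on a fixed tuple of elements, say of length $n$, that generates a dense subgroup. The resulting point of $G^n$ has a closed orbit \cite{Ric}. We conclude because the morphism $G^n/\!\!/G\to\GL(V)^n/\!\!/\GL(V)$ is finite \cite{Vin}.
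\end{proof}

\begin{defi}
Let $\calE_0,\calE_0'$ be geometrically semi-simple complex coefficient objects, with fibres $V,V'$ and monodromy groups $G,G'$. A \textit{matching} is a linear isomorphism $\psi:V\to V'$ that carries $G^{\der}$ onto $G'^{\der}$ and, for every local point $z$, carries $\WD_z(\calE_0)$ to a $G'^{\der}$-conjugate of $\WD_z(\calE_0')$.
\end{defi}

\begin{rema}\label{matching:r}
By \S\ref{groups:p}.(c), a matching carries $G^{\red}$ onto $G'^{\red}$. It therefore sends a summand $\calF_{i}$ of the semi-simplification of $\calE_0$ to a compatible summand $\calF'_{i}$. For any finite list of such summands and any $a_i\in\C^\times$, the sum of the restrictions of $\psi$ is a matching between $\bigoplus\calF_{i}^{(a_i)}$ and $\bigoplus\calF_{i}'^{(a_i)}$. The existence of a matching does not depend on $x$.
\end{rema}

\subsection{Cohomology}

\subsubsection{}
For a projective variety $X$ over $\F$ we write $H_\ell(X)$ for its total $\ell$-adic cohomology. If $\ell=p$, this means the rigid cohomology of a model over a finite field, extended to $\Q_p^{\mathrm{nr}}$, and we use the six operations of \cite{AC} and \cite{Abe}. Tate twists are trivialized over $\F$. If $X$ is smooth, the weak and hard Lefschetz theorems hold, the characteristic polynomial of Frobenius on $H^i_\ell(X)$ is rational and independent of $\ell$, and the K\"unneth projectors are given by cycles independent of $\ell$ (\cite{De2}, \cite{KM}).

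We say that an operator $\eta$ of degree $2$ on a graded space $M$ \textit{satisfies HL around $c$} if $\eta^j:M^{c-j}\to M^{c+j}$ is bijective for all $j\geq0$. If $c$ is not mentioned, it is $0$. In that case $\eta$ is the raising operator of an action of $\sltwo$, whose lowering operator we denote by $\Lambda_\eta$. We write $S_m$ for the irreducible $\sltwo$-module of highest weight $m$.

\subsubsection{}\label{families:p}
Let $f:\calZ\to C$ be a flat projective morphism to a smooth curve. We write $\calH_\ell(\calZ)$ for the sum of the $R^if_*$ of the constant object, over a dense open $j:U\hookrightarrow C$ where they are coefficient objects. A point $s\in C(\F)$ gives a fibre functor $\omega_s$ as above. The stalk of $j_*\calH_\ell(\calZ)$ at $s$ consists of the inertia invariants in $\Ker N$; for $\ell=p$ these are the horizontal sections over the Robba ring. We obtain a functorial ring homomorphism
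$$\spe:H_\ell(\calZ_s)\to\Ker\big(N\mid\omega_s\calH_\ell(\calZ)\big).$$
Trace maps commute with base change (for $\ell=p$ see \cite[\S1.5]{Abe}). Thus, if $\sum m_iZ_i$ is the cycle of $\calZ_s$,
\begin{equation}\label{trace:e}
\textstyle\int\spe(a)=\sum_i m_i\int_{Z_i}a.
\end{equation}

Suppose that $\calZ$ is smooth over $\F$. Then $\calH^i_\ell(\calZ)$ is pure of weight $i$, so these objects are compatible as $\ell$ varies. The total direct image is a sum of shifts of the $j_*\calH^i_\ell(\calZ)$ and of punctual objects. An ample class satisfies HL on its perverse cohomology, around $\dim\calZ$. See \cite[\S\S5.3--5.4]{BBD} for $\ell\neq p$, and \cite[\S4]{AC} and \cite[Theorem 2.7]{Car} for $\ell=p$.

\subsubsection{}\label{wss:p}
Suppose that $\calZ\to C$ is strictly semi-stable at $s$, with fibre $Y$. Then $\spe$ is surjective (\cite[Th\'eor\`eme 3.6.1]{De2}, \cite{CT}). Let $Y_k$ be the disjoint union of the $(k+1)$-fold intersections of components of $Y$, and let $\partial:H_\ell(Y_k)\to H_\ell(Y_{k+1})$ be the alternating restriction map. For weight reasons, the image of $H_\ell(Y)$ in $H_\ell(Y_0)$ is $\Ker\partial$.

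The first page of the weight spectral sequence (\cite{RZ}, \cite{Mok}, \cite{Nak}) is
$$\sE(Y)=\bigoplus_k H_\ell(Y_k)\otimes S_k.$$
It is a module over $\sltwo\times\sltwo$. The raising operators are the monodromy $N$, acting on $S_k$, and an ample class $L$, acting on $H_\ell(Y_k)$. The differential $d$ has weight $(1,1)$ and commutes with $N$ and $L$. Up to signs, its components are $\partial$ and the transposed Gysin maps $\partial^t$.

The sequence degenerates at the second page, so the dimension of $H(\sE(Y),d)$ is the total Betti number of the generic fibre. Both $N$ and $L$ satisfy HL on $H(\sE(Y),d)$. For $N$ this is the weight--monodromy theorem (\cite[Th\'eor\`eme 1.8.4]{De2}, \cite[Theorem 5.1]{CT}, \cite[Theorem 5.5.2]{Nak}). For $L$, which acts on the spectral sequence, it follows from the hard Lefschetz theorem for the smooth fibres. When $\ell=p$, one uses here that the abutment is the fibre at $s$ of the logarithmic extension of $\calH_p(\calZ)$ \cite[\S3]{CT}.

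\section{Motivated classes}\label{motivated:s}

\subsection{First definitions}
In this subsection and the next, varieties are smooth and projective over $\F$. We put $\bH(X):=\prod_\ell H_\ell(X)$, where $\ell$ runs over all primes. A class in $\bH(X)$ is \textit{algebraic} if it comes from one cycle with rational coefficients. The following is Andr\'e's definition, applied to all primes at once.

\begin{defi}
A class in $\bH(Z)$ is \textit{strictly motivated} if it is a sum of classes $\alpha(u\beta)$. Here $\beta$ is an algebraic class on a product $X=X_1\times\dots\times X_n$ of connected polarized varieties, $u\in U(\sltwo)_\Q^{\otimes n}$ acts through the polarizations, and $\alpha$ is an algebraic correspondence from $X$ to $Z$.

Let $\calR_0$ be the ring of strictly motivated classes on the point. Let $\calR$ be obtained from $\calR_0$ by inverting the elements all of whose components are non-zero. A class is \textit{motivated} if it is an $\calR$-linear combination of strictly motivated classes.
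\end{defi}

Motivated classes are stable under external products and algebraic correspondences. Hence motivated correspondences are stable under composition, tensor product, transposition and partial trace. They include the operators $\Lambda_L$ for $L$ ample. Koszul signs can be ignored, because the K\"unneth projectors are algebraic. In particular, the characteristic polynomial of a motivated endomorphism has coefficients in $\calR$.

\begin{lemm}\label{inverse:l}
Let $u$ be a motivated endomorphism whose rank is independent of $\ell$ and which, for every $\ell$, is bijective on its image. Then there is $u^+\in\calR[u]$ such that $uu^+$ is the identity on $\Img u$.
\end{lemm}
\begin{proof}
The characteristic polynomial of $u$ on $\Img u$ is that of $u$ divided by a fixed power of the variable. Its coefficients lie in $\calR$ and its constant term is invertible. Apply the Cayley--Hamilton theorem.
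\end{proof}

\subsection{The ring of motivated numbers}
The standard conjecture of Lefschetz type implies that $\calR=\Q$. A weaker property is enough for our purposes.

\begin{prop}\label{domain:p}
The ring $\calR$ is an integral domain contained in $\prod_\ell\Q_\ell$.
\end{prop}

Let $(X,L)$ be a connected polarized variety of dimension $d$, and let $0<2i<d$. For an algebraic class $\gamma$ of dimension $i$ we put
$$\fq(\gamma):=\int_X\gamma\cdot(L^{d-2i})^{-1}\gamma\ \in\calR_0.$$
Its $p$-component is fixed by the semi-linear crystalline Frobenius, so it lies in $\Q_p$. We say that $\gamma$ has \textit{degree zero} if $\int\gamma L^i=0$. The proof of the proposition requires three lemmas.

\begin{lemm}\label{normal:l}
Let $y\in\calR_0$ and let $\ell_0$ be a prime with $y_{\ell_0}\neq0$. There exist $(X,L,i)$ as above, with $b_{2i}(X)$ odd, and classes $\gamma,\gamma'$ of dimension $i$ and degree zero, such that $\fq(\gamma)-\fq(\gamma')\in\Q^\times y$ and $\fq(\gamma)\fq(\gamma')$ is non-zero of odd valuation at $\ell_0$.
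\end{lemm}
\begin{proof}
We can write $y$ as a sum of numbers $\int\alpha\cdot u\beta$ on a single product $X'=X_1\times\dots\times X_n$, of dimension $d'$, with $\alpha,\beta$ algebraic. The operators $u$ act through $\mathcal A=\prod_{\mathbf j}\End(S_{\mathbf j})$. Here $S_{\mathbf j}=S_{j_1}\boxtimes\dots\boxtimes S_{j_n}$ and $j_k\leq\dim X_k$.

For each $\mathbf j$, choose $\theta_{\mathbf j}\in\mathcal A$ that sends the weight $\mathbf j$ to the weight $-\mathbf j$, kills the other weights, and is non-zero on $S_{\mathbf j}$. It vanishes on $S_{\mathbf j'}$ unless $\mathbf j'\geq\mathbf j$. By descending induction, $\mathcal A$ is spanned by the elements $a\theta_{\mathbf j}b$, with $a,b$ monomials in the $n$ polarizations. Hence
$$y=\sum_k\int\alpha_k\cdot\theta_{\mathbf j_k}\beta_k,$$
with $\alpha_k,\beta_k$ algebraic of weight $\mathbf j_k$. Algebraic classes have even degree, so only weights with $|\mathbf j|\equiv d'\pmod 2$ occur.

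For these weights we make a specific choice. Put $J=d'+2$ and $m=J-|\mathbf j|$. Let $\theta_{\mathbf j}$ be the component, from weight $(\mathbf j,m)$ to weight $(-\mathbf j,-m)$, of the inverse of the $J$-th power of the total raising operator on $(-)\otimes S_m$. It is non-zero on $S_{\mathbf j}$, because $J$ is the highest total weight of $S_{\mathbf j}\otimes S_m$.

Let $B=(\PP^1)^{2e}$ with $e$ large. Its cohomology is spanned by algebraic classes. Over $\Q$, these contain pairwise orthogonal non-degenerate submodules isomorphic to the $S_{J-|\mathbf j_k|}$, all orthogonal to the powers of the polarization. Let $\sigma_k$ be their highest weight vectors. For suitable $c_k\in\Q^\times$, the classes $\alpha=\sum\alpha_k\otimes\sigma_k$ and $\beta=\sum c_k\beta_k\otimes\sigma_k$ on $X'\times B$ satisfy
$$y=\int\alpha\cdot(L^{J})^{-1}\beta,$$
where $L$ is the product polarization. They have degree zero and dimension $i=e-1$. In particular $y\in\prod_\ell\Q_\ell$.

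Let $X$ be the blow-up of $X'\times B$ at six or seven points, the number being chosen so that $b_{2i}(X)$ is odd. Polarize it by a large multiple of $L$ minus the sum of the exceptional divisors. This multiplies $\fq$ on the old classes by a non-zero rational number. The exceptional classes $\tau$ of dimension $i$ and degree zero are $\fq$-orthogonal to the old ones. On them, $\fq$ is a definite rational quadratic form of rank at least $5$, so its values are dense in $\Q_{\ell_0}$.

Put $\gamma=\alpha+\beta+\tau$ and $\gamma'=\alpha-\beta+\tau$. The difference $\fq(\gamma)-\fq(\gamma')$ lies in $\Q^\times y$ and does not depend on $\tau$. Choose $\tau$ so that the valuation of $\fq(\gamma')$ at $\ell_0$ is finite, larger than that of the difference, and of the opposite parity.
\end{proof}

\begin{lemm}\label{smoothing:l}
Let $L$ be very ample, let $\gamma,\gamma'$ have dimension $i$ and degree zero, and put $c=d-i$. There is an integer $\kappa\neq0$ with the following property. For every integer $\nu>0$, there exist $t\in\nu\mathbb Z$ and smooth connected subvarieties $Y,Y'\subseteq X$ with
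$$[Y]=\kappa\gamma+tL^c,\qquad[Y']=\kappa\gamma'+tL^c,$$
whose normal bundles $\mathcal N$ have the same numbers $\int c_j(\mathcal N)L^{i-j}$.
\end{lemm}
\begin{proof}
After multiplication by a common integer, $\gamma$ and $\gamma'$ are Chern characters of elements of $K_0(X)$. Every vector bundle is a subbundle of some $\calO(a)^{n}$. So these elements become classes of vector bundles after adding $n[\calO(a)]$, for a common choice of $a$ and $n$. Twisting, we obtain bundles $\calV,\calV'$ of rank $n$ with
$$\ch\calV=e^{bL}\gamma+ne^{aL},\qquad\ch\calV'=e^{bL}\gamma'+ne^{aL},$$
where the new $a$ is divisible by $\nu$, and the tautological classes $\zeta$ on $\PP(\calV)$ and $\PP(\calV')$ are very ample.

Let $Y\subseteq\PP(\calV)$ be the intersection of $n-1+c$ general members of $|\zeta|$. It is smooth and connected of dimension $i$. The subschemes of length two of the fibres of $\PP(\calV)\to X$ form a family of dimension $d+2(n-1)$. Each imposes $2(n-1+c)$ conditions, and $2c>d$. Hence $Y\to X$ is a closed immersion. The class of $Y$ is the $c$-th Segre class
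$$(c-1)!\,\gamma+\tbinom{n+c-1}{c}a^cL^c.$$

In $K$-theory, the normal bundle of $Y$ in $X$ is $(n-1+c)\calO(\zeta)-T_{\PP(\calV)/X}$. The numbers in the statement are thus integrals over $X$ of universal polynomials in $L$ and $\gamma$. The terms involving $\gamma$ vanish, since $\gamma^2=0$ and $\gamma$ has degree zero. We construct $Y'$ from $\calV'$ in the same way.
\end{proof}

A smooth subvariety of dimension $i$, in a variety of dimension greater than $2i$, lies in smooth hypersurface sections of all large degrees \cite{KA}. In particular, it lies in smooth complete intersections of dimension $2i+1$.

\begin{lemm}\label{disc:l}
Suppose that $L$ is very ample and $b_{2i}(X)$ is odd. Let $Y\subseteq X_1\subseteq X$, with $Y$ smooth and connected of dimension $i$, and $X_1$ a smooth complete intersection of class $eL^{d-2i-1}$. For every large even $m$, there exist a smooth $Z\subseteq X_1$ in $|mL|$ containing $Y$, and $r\in\Q^\times$, with the following property. For every $\ell$, the component $\delta_\ell$ of
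$$\delta:=(Y\cdot Y)_Z-\fq([Y])/(em)$$
is non-zero, and modulo squares
$$\disc H^{2i}_\ell(Z)=r\cdot\delta_\ell\cdot\disc\big(H_\ell^{2i}(X),\,emL^{d-2i}\big).$$
\end{lemm}
\begin{proof}
Let $Z\supseteq Y$ be any smooth member. Let $\widetilde Z\subseteq\widetilde X_1$ be the blow-ups along $Y$, and $\epsilon$ the exceptional class. For large $m$ the system $|mL-\epsilon|$ is very ample, and $\widetilde Z$ belongs to it. We have
\begin{align*}
H^{2i}_\ell(\widetilde X_1)&=H^{2i}_\ell(X)\oplus\textstyle\bigoplus_{j=1}^{i}H^{2i-2j}_\ell(Y)\epsilon^j,\\
H^{2i}_\ell(\widetilde Z)&=H^{2i}_\ell(Z)\oplus\textstyle\bigoplus_{j=1}^{i-1}H^{2i-2j}_\ell(Y)\epsilon^j.
\end{align*}
Restriction is injective by the weak Lefschetz theorem. It is the identity on the summands with $1\le j<i$, and modulo these it sends $\epsilon^i$ to $\pm[Y]$. Therefore $[Y]\notin H^{2i}_\ell(X)$, and the quotient $V_\ell$ of $H^{2i}_\ell(Z)$ by $H^{2i}_\ell(X)$ and $[Y]$ is the vanishing cohomology of $\widetilde Z$. By adjunction, the Euler characteristic of $Z$ is divisible by $m$. Hence $b_{2i}(Z)$ is even, and so is $\dim V_\ell$.

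We now choose $Z$. Away from the exceptional divisor, $|mL-\epsilon|$ generates $2$-jets at one point and $1$-jets at two points. Its members that are singular at some point of the exceptional divisor have codimension at least $2$. The usual dimension count shows that the generic pencil is a Lefschetz pencil. Fix a prime $\ell_1\neq p$. By \cite[4.4.1 and 4.4.9]{De2}, the geometric monodromy on $V_{\ell_1}$ is either open in the orthogonal group or a Weyl group of type $A$, $D$ or $E$.

In all cases it contains an element without the eigenvalues $\pm1$, because the rank is even. For $A_{2k}$, $E_6$ and $E_8$ take a Coxeter element. For $D_{2k}$ take an element with characteristic polynomial $(T^{2k-2}+1)(T^2+1)$. By Chebotarev's theorem we can choose a smooth $Z$, over a finite field of definition of all the data, whose Frobenius $\Phi$ has no eigenvalue $\pm1$ on $V_{\ell_1}(i)$. The characteristic polynomial of $\Phi$ on $V_\ell(i)$ is rational and independent of $\ell$. Put $r=\det(\Phi-\Phi^{-1}\mid V_\ell(i))\in\Q^\times$.

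The subspace $H^{2i}_\ell(X)\subseteq H^{2i}_\ell(Z)$ is non-degenerate, with the form in the statement. Let $y\neq0$ be the projection of $[Y]$ to its orthogonal complement, so that $y^2=\delta_\ell$. In this complement, $y$ spans the generalized eigenspace of the isometry $\Phi$ for the eigenvalue $1$. Hence $\delta_\ell\neq0$, and the orthogonal of $y$ in the complement is $V_\ell$. Finally, the form $\langle a,(\Phi-\Phi^{-1})b\rangle$ on $V_\ell$ is alternating and non-degenerate. Its determinant is a square, so $\disc V_\ell=r$ modulo squares.
\end{proof}

\begin{proof}[Proof of Proposition \ref{domain:p}]
It suffices to treat $\calR_0$, which lies in $\prod_\ell\Q_\ell$ by Lemma \ref{normal:l}. Let $y\in\calR_0$ be non-zero. We claim that \textit{there is a non-square $r_y\in\Q^\times$ which is a square in $\Q_\ell$ for every $\ell\neq p$ such that $y_\ell=0$}.

Choose $\ell_0$ with $y_{\ell_0}\neq0$. Apply Lemma \ref{normal:l}, replace $L$ by a very ample multiple, and apply Lemma \ref{smoothing:l}. Then apply Lemma \ref{disc:l} to $Y$ and to $Y'$, using the same degrees. We obtain $(Z,r,\delta)$ and $(Z',r',\delta')$. The integers $(Y\cdot Y)_Z$ and $(Y'\cdot Y')_{Z'}$ are equal, because they are determined by the degrees and by the Chern numbers of Lemma \ref{smoothing:l}. Moreover,
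$$em\,\delta=em\,(Y\cdot Y)_Z-t^2L^d-\kappa^2\fq(\gamma),$$
and similarly for $\delta'$. Hence $\delta_\ell=\delta'_\ell$ whenever $y_\ell=0$. Taking $t$ and $m$ highly divisible by $\ell_0$, we also ensure that $\delta\delta'$ has odd valuation at $\ell_0$.

The varieties $Z$ and $Z'$ are smooth complete intersections in $X$ of the same multidegree. For $\ell\neq p$ their middle cohomology groups are therefore isometric, and $rr'\delta_\ell\delta'_\ell$ is a square. For $\ell=p$, both groups contain unimodular lattices, by integral Poincar\'e duality for crystalline cohomology \cite{Ber}. So $rr'\delta_p\delta'_p$ has even valuation. It follows that $r_y:=rr'$ has odd valuation at $\ell_0$ and satisfies the claim.

Now suppose that $yy'=0$ with $y,y'\neq0$. For every $\ell\neq p$, one of $r_y$ and $r_{y'}$ is a square in $\Q_\ell$. A group is never the union of two proper subgroups, so this contradicts Chebotarev's theorem for $\Q(\sqrt{r_y},\sqrt{r_{y'}})$.
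\end{proof}

\begin{coro}\label{constant:c}
Let $y\in\calR$. If the numbers $\iota(y_\ell)\in\C$ take finitely many values as $(\ell,\iota)$ varies, then $y\in\Q$.
\end{coro}
\begin{proof}
The set of values is stable under $\Aut(\C)$, so $y$ is killed by a non-zero rational polynomial. Since $\calR$ is a domain, we can take this polynomial irreducible. It has a root in every $\Q_\ell$, so it is linear by Chebotarev's theorem.
\end{proof}

\subsection{Averaging over the monodromy group}

\begin{nota}\label{curve:n}
Let $(C_0,x)$ be a smooth geometrically connected pointed curve over $\Fq$, with function field $F$. Let $\overline F$ be an algebraic closure of the function field of its universal cover. Every place $v$ of $\overline F$ defines a local point with $K=F_v$. We write $W_v\subseteq\Aut(\overline F/F)$ for its Weil group, and $W_v^+$ for the set of elements that act on $\F$ as the $q^a$-th power with $a\geq0$.

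A \textit{cover} is a smooth projective curve over $\F$ whose function field is a finite extension of $F\F$ in $\overline F$. A place of $\overline F$ gives a point on every cover. We fix a place above the base point of the universal cover. A \textit{family} is a smooth projective scheme $M$, of pure relative dimension, over an open neighbourhood of $x$ in $C_0$.

Let $\Pi$ be the equivariant projector of $H_\ell(M_x)$ onto the $G^{\der}$-invariants. Over a large cover, independent of $\ell$ by \S\ref{companions:p}, these invariants are the global sections of $\calH_\ell(M)$. Hence $\Pi$ also defines a canonical map $\omega_v\calH_\ell(M)\to H_\ell(M_x)$.
\end{nota}

\begin{defi}
An element of $\prod_\ell\omega_v\calH_\ell(M)$ is \textit{$v$-motivated} if it is a sum of elements $g_*\spe(\tilde y)$ of the following kind. The morphism $g:M'\to M_{\overline F}$ has a smooth projective source, which has a flat projective model $\calM'$ over a cover. The class $\tilde y\in\prod_\ell H_\ell(\calM'_v)$ becomes motivated on every smooth projective variety that maps to $\calM'_v$.
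\end{defi}

Fibre products of models show that this notion is stable under external products.

\begin{prop}\label{average:p}
The endomorphism $\Pi$ of $\bH(M_x)$ is motivated. If $y$ is $v$-motivated, then $\Pi y\in\bH(M_x)$ is motivated.
\end{prop}
\begin{proof}
Let $C'$ be a large cover and $\overline M$ a projective model of $M$ over $C'$. Let $\calZ$ be a smooth projective variety, flat over $C'$, with a $C'$-morphism $g:\calZ\to\overline M$. Let $\xi$ be the class of a fibre and $\eta$ an ample class on $\calZ$.

By \S\ref{families:p}, the restriction map $\res$ from $H_\ell(\calZ)$ to the global sections of $\calH_\ell(\calZ)$ is surjective. The Poincar\'e pairing is non-degenerate on these sections, and $\int_\calZ ab\,\xi=\langle\res a,\res b\rangle$. Hence $\Ker\xi=\Ker(\res)$, and the rank of $\xi$ is independent of $\ell$.

Let $\mathcal P$ be the sum of the perverse cohomology objects of the direct image on $C'$. The decomposition theorem gives $\Img\xi=H^1(C',\mathcal P)$ and $\Ker\xi/\Img\xi=H^0(C',\mathcal P)$. By the relative hard Lefschetz theorem, Lemma \ref{a-square:l} applies, and $\xi\Lambda_\eta$ is bijective on $\Img\xi$. Lemma \ref{inverse:l} then gives a motivated $\xi^+$ with $\xi\xi^+\xi=\xi$.

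The map $R=g_*\circ\res:\bH(\calZ)\to\bH(M_x)$ is an algebraic correspondence. For $b\in\omega_v\calH_\ell(\calZ)$, let $b^\flat\in H_\ell(\calZ)$ represent the linear form $a\mapsto\langle\res a,b\rangle$. If the projection of $b$ to the global sections is $\res a_0$, then $b^\flat=\xi a_0$ and $\res(\xi^+b^\flat)=\res a_0$. Therefore
$$\Pi g_*b=R\,\xi^+b^\flat.$$
Taking for $g$ an alteration \cite[Theorem 4.1]{dJ}, we get $\deg(g)\,\Pi=R\xi^+R^t$, where the degree is locally constant. This proves the first assertion.

For the second, let $y=g_*\spe(\tilde y)$, with $M'$ connected. Take for $\calZ$ an alteration of the closure of the graph of $g$ in $\calM'\times_{C'}\overline M$. Put $b=\spe(\tilde y|_{\calZ_v})$, so that $g_*b$ is a positive multiple of $y$. By \eqref{trace:e}, $b^\flat$ is a rational combination of Gysin images of the inverse images of $\tilde y$ on smooth alterations of the components of $\calZ_v$. So $b^\flat$ is motivated, and hence so is $\Pi y$.
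\end{proof}

\subsection{Degenerate fibres}

\begin{lemm}\label{harmonic:l}
In the situation of \S\ref{wss:p}, there is $\tilde c\in\prod_\ell H_\ell(Y)^{\otimes2}$ whose restriction to $Y_0\times Y_0$ is motivated, and such that the image of $\spe^{\otimes 2}(\tilde c)$ in $P\otimes P$ is the inverse of the Poincar\'e pairing on $P$.
\end{lemm}
\begin{proof}
Let $Y'$ be the fibre of a general hypersurface section of $\calZ$, which is again strictly semi-stable at $s$. The restriction and Gysin maps between $\sE(Y)$ and $\sE(Y')$ commute with $d$, $N$ and $L$. By the Lefschetz theorems on the strata, $\sE(Y')$ is the direct sum of the image of the first map and the kernel of the second. That image is isomorphic to $L\sE(Y)$. Repeating the construction, we see from \S\ref{wss:p} that $\sE(Y)$ satisfies the hypothesis of Proposition \ref{a-laplace:p}.

The Laplacian $\square$ of that proposition is motivated. It is bijective on its image, and its kernel has dimension independent of $\ell$. By Lemma \ref{inverse:l}, the projector $e$ onto $\Ker\square$ is motivated. Both $\square$ and $e$ preserve $H_\ell(Y_0)$, which is the space of invariants of the first $\sltwo$. Put $Q=eH_\ell(Y_0)$.

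The space $Q$ is stable under $L$ and $\Lambda_L$, and lies in $\Ker\partial=(\Img\partial^t)^\perp$. On the other hand, $\square H_\ell(Y_0)$ lies in the $\sltwo$-module generated by $\Img\partial^t$, so it is orthogonal to $Q$. Thus $e$ is the orthogonal projector of $H_\ell(Y_0)$ onto $Q$. If $a\in\Ker\partial$, then $(1-e)a$ is $d$-exact, so it lies in $\Img\partial^t$. Hence $Q$ is a complement of the radical of $\Ker\partial$.

The maps from $H_\ell(Y)$ to $\Ker\partial$ and to $\Ker N$ are surjective. By \eqref{trace:e}, they induce the same pairing on $H_\ell(Y)$. Dividing by the radicals, we obtain an isometry $Q\simeq P$. We take for $\tilde c$ any lift of the class of $e$ in $Q\otimes Q$.
\end{proof}

We return to Notation \ref{curve:n}. Given $(\ell,\iota)$, let $\pi_v$ be the equivariant projector onto the invariants of $\phi_v(\SL_2)$ in the fibre of $\calH_\ell(M)$. The \textit{average} of an endomorphism is its equivariant projection to the $G^{\der}$-invariant endomorphisms.

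\begin{prop}\label{local:p}
Let $M_1,\dots,M_n$ be families and $w_1,\dots,w_n\in W_v^+$. There is a motivated endomorphism of $\bH(\prod_jM_{j,x})$ which, for every $(\ell,\iota)$, is the average of $\bigotimes_j\phi_v(w_j)\pi_v$.
\end{prop}
\begin{proof}
We first consider one family $M$ and one element $w$. By \cite[Theorem 8.2]{dJ}, there is an alteration $g:M'\to M_{\overline F}$ with a projective model $\calM'$, over a cover, which is strictly semi-stable at $v$. Let $Y$ be its fibre and $\tilde c$ the class of Lemma \ref{harmonic:l}, divided by the degree of $g$ on each component. Then $y=(g\times g)_*\spe(\tilde c)$ lies in $\Ker N\otimes\Ker N$, and its image in $P\otimes P=\End(P)$ is the identity.

Suppose that $w$ acts on $\F$ as the $q^a$-th power. The composition $\sigma$ of $w$ with the $q^a$-th root map is an $\F$-automorphism of $\overline F$ that fixes $v$. The conjugate model ${}^\sigma\!\calM'$ therefore has the same fibre $Y$. There is a relative Frobenius $\mathrm{Fr}:{}^\sigma M_{\overline F}\to M_{\overline F}$. On $\Ker N$, the action of $w$ before semi-simplification is the transport by $\sigma$ followed by $(\mathrm{Fr}^*)^{-1}=q^{-a\dim M_{\overline F}}\mathrm{Fr}_*$. For $\ell\neq p$, this holds because the absolute Frobenius acts trivially. For $\ell=p$, it is the linearization that defines the action of the Weil group. Hence
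$$(1\otimes w)y=q^{-a\dim M_{\overline F}}\big(g\times(\mathrm{Fr}\circ{}^\sigma\!g)\big)_*\spe(\tilde c),$$
where $\tilde c$ is now viewed on the fibre $Y\times Y$ of the product of $\calM'$ and ${}^\sigma\!\calM'$ over a common cover. So $(1\otimes w)y$ is $v$-motivated.

The characteristic polynomial of $w$ on $\omega_v\calH_\ell(M)$ is rational and independent of $\ell$ (\cite[Th\'eor\`eme 9.8]{De1}, \cite{CL}). The semi-simple part of $w$ is therefore a fixed rational polynomial in $w$. We obtain a $v$-motivated element of $\Ker N\otimes\Ker N$ which has the same image in $P\otimes P$ as $\phi_v(w)\pi_v$.

Now take the external product of these elements for the pairs $(M_j,w_j)$. It differs from $\bigotimes\phi_v(w_j)\pi_v$ by a sum of tensors that have one factor in $\Img N$ and all the others in $\Ker N$. Such tensors lie in the image of the total operator $N\in\operatorname{Lie}G^{\der}$, so they have average zero. We conclude by Proposition \ref{average:p}.
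\end{proof}

\section{Independence of the local parameters}\label{independence:s}

The results of the introduction will follow from the next theorem.

\subsection{The case of curves}

\begin{theo}\label{matching:t}
Any two compatible semi-simple complex coefficient objects over $X_0$ admit a matching.
\end{theo}

We start with the cohomology of a family over a curve, using Notation \ref{curve:n}. On a curve it is enough to test a matching at the places of $\overline F$. Indeed, a local point either factors through a finite extension of some $F_v$, or factors through a closed point. In the first case its parameter is a restriction of the one at $v$. In the second it is unramified and given by a power of a Frobenius.

\begin{prop}\label{family:p}
Let $M$ be a family. The complex coefficient objects $\calH_\ell(M)$ attached to any two pairs $(\ell,\iota)$ admit a matching.
\end{prop}
\begin{proof}
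For each $(\ell,\iota)$, let $V=H_\ell(M_x)\otimes_\iota\C$ and let $G\subseteq\GL(V)$ be the reductive part of the monodromy group.

\textit{Step 1: motivated tensors.} For a place $v$ not above $x$, choose an elliptic curve $T$ over $F$ with good reduction at $x$ and split multiplicative reduction at $v$. On the fibre $S$ of $\calH^1_\ell(T)$, the group $\SL_2$ acts by the standard representation, and $\phi_v(w)$ acts by a scalar $\chi(w)\neq0$ independent of $(\ell,\iota)$. For $k,n\geq0$ and $w\in W_v^+$, put
$$\tau_{k,n}(w):=\chi(w)^n\int_{\mathrm{SU}_2}\tr(h)^n\,\phi_v(w,h)^{\otimes k}\,dh\ \in\End(V^{\otimes k}).$$
This is the partial trace over $S^{\otimes n}$ of the endomorphism $\phi_v(w)\pi_v$ of $V^{\otimes k}\otimes S^{\otimes n}$. For $v$ above $x$, the group $\SL_2$ acts trivially and we only use $n=0$.

Let $\mathcal T$ be the family of endomorphisms of tensor powers of $V$ formed by:
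\begin{itemize}
\item[--] the projectors $\Pi$ of the spaces $V^{\otimes k}$;
\item[--] for each place $v$, the averages of all tensor products of operators $\tau_{k,n}(w)$ attached to $v$.
\end{itemize}
All of them are motivated. For the projectors this is Proposition \ref{average:p}. For the averages, apply Proposition \ref{local:p} to the families $M^k\times T^n$, then apply the K\"unneth projectors of $T_x$ and take partial traces.

\textit{Step 2: their invariants are constant.} The $\GL(V)$-invariant polynomials in the members of $\mathcal T$ are spanned by the functions $\tr(s\circ(u_1\otimes\dots\otimes u_m))$, with $u_j\in\mathcal T$ and $s$ a permutation of the tensor factors. By Step 1, each of these functions is given by an element of $\calR$. Its value depends only on the subgroup $G\subseteq\GL(V)$ and on the $G^\circ$-classes of finitely many $\phi_v$, up to simultaneous isomorphism.

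By \S\ref{companions:p}, the pair $(G^\circ,V)$ and the order of $\pi_0(G)$ are independent of $(\ell,\iota)$. The linear algebraic group $N_{\GL(V)}(G^\circ)/G^\circ$ has finitely many conjugacy classes of subgroups of a given order. So there are finitely many possibilities for $(G,V)$. The semi-simple representation of $W_v$ on $V$ is independent of $(\ell,\iota)$, by \cite{De1} and \cite{CL}. By Lemma \ref{finite:l}, there are finitely many possibilities for each $\phi_v$. Corollary \ref{constant:c} now shows that every invariant is independent of $(\ell,\iota)$.

\textit{Step 3: reconstruction.} Choose a hermitian form on $V$ for which $G$ is self-adjoint. Maximal compact subgroups of $G$ are conjugate under $G^\circ$. Hence, after conjugating each $\phi_v$, we may assume that the Zariski closure of its image is self-adjoint. The same is then true for its normal subgroups $\overline{\phi_v(W_v)}$ and $\phi_v(\SL_2)$.

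The operator $\tau_{k,n}(w)$ is the product of $\chi(w)^n\phi_v(w)^{\otimes k}$ and of a real combination of isotypic projectors of $\SL_2$, which commutes with it. Also, $\phi_v(W_v^+)$ is Zariski-dense in $\overline{\phi_v(W_v)}$. So, for fixed $v,k,n$, the span of the $\tau_{k,n}(w)$ is stable under adjunction. Therefore $\mathcal T$ is self-adjoint in the sense of \S\ref{a-orbits:ss}.

Take two pairs $(\ell,\iota)$, and mark by a prime the objects attached to the second. By Step 2 and Lemma \ref{a-orbits:l}, there is an isomorphism $\psi:V\to V'$ that carries $\mathcal T$ to $\mathcal T'$. We use it to identify $V$ and $V'$. A reductive subgroup of $\SL(V)$ is determined by its invariants in the tensor powers of $V$. Hence $G^{\der}=G'^{\der}$.

Fix $v$. The $G^{\der}$-invariant polynomials in the operators $\tau_{k,n}(w)$ are linear functions of the averages of their tensor products. They therefore take the same values on the $\tau$ and on the $\tau'$. By Lemma \ref{a-orbits:l} again, after conjugating $\phi'_v$ by an element of $G^{\der}$ we have $\tau_{k,n}(w)=\tau'_{k,n}(w)$ for all $k,n,w$.

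Write the function $\sum_{j<\dim V}(j+1)\tr(h\mid S_j)$ on $\mathrm{SU}_2$ as $\sum_nc_n\tr(h)^n$. By the orthogonality relations,
$$\phi_v(w)=\sum_nc_n\chi(w)^{-n}\tau_{1,n}(w).$$
For $v$ above $x$ we simply have $\phi_v(w)=\tau_{1,0}(w)$. So $\phi_v$ and $\phi_v'$ agree on $W_v^+$, and hence on $W_v$. The projectors $\tau_{k,0}(1)$ show that $\phi_v(\SL_2)=\phi'_v(\SL_2)$. Two surjections of $\SL_2$ onto this group differ by conjugation by one of its elements. Such an element lies in $G^{\der}$ and commutes with $\phi_v(W_v)$. Thus $\phi_v$ and $\phi_v'$ are $G^{\der}$-conjugate, and $\psi$ is a matching.
\end{proof}

\begin{coro}\label{curves:c}
Theorem \ref{matching:t} holds for curves.
\end{coro}
\begin{proof}
By L.~Lafforgue's theorem, every irreducible lisse sheaf $\calF_0$ on $C_0$ has a twist which, over a dense open, is a subquotient of the cohomology of a smooth projective family. Let us recall the deduction. By \cite[Th\'eor\`eme VI.27]{Laf}, a twist of $\calF_0\boxtimes\calF_0^\vee$ occurs in the compactly supported cohomology of a stack of shtukas of finite type. Fix the second leg at a general closed point, pass to the coarse space, stratify, and apply \cite[Theorem 4.1]{dJ}. A twist of $\calF_0$ then occurs in the cohomology of a smooth projective variety over a finite extension of $F$. After a Frobenius twist the extension is separable, and we regard the variety as an $F$-variety.

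By \S\ref{companions:p}, the same statement holds for overconvergent $F$-isocrystals. Let $\calE_0,\calE_0'$ be as in the theorem. We take disjoint unions and products with projective spaces, shrink $C_0$, and move $x$. We may then assume that $\calE_0$ is a sum of twists of irreducible subquotients of one $\calH_\ell(M)$. Shrinking changes neither the groups nor the set of places of $\overline F$. Proposition \ref{family:p} and Remark \ref{matching:r} give a matching between $\calE_0$ and a compatible semi-simple object with the same coefficients as $\calE'_0$. That object is isomorphic to $\calE_0'$.
\end{proof}

\subsection{Local constancy}

\begin{lemm}\label{constancy:l}
Let $\calE_0$ be an \'etale lisse sheaf or an overconvergent $F$-isocrystal over $X_0$, and let $X'_0\to X_0$ be the cover with group $\pi_0(G)$. Let $z$ be a local point. If $z'\in X_0(K)$ is close enough to $z$, and is marked by the point of $X_0'(\overline K)$ close to the marking of $z$, then $\WD_{z'}(\calE_0)$ is $G^\circ$-conjugate to $\WD_z(\calE_0)$.
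\end{lemm}
\begin{proof}
Suppose first that $\ell\neq p$. Let $\Gamma$ be the compact image of the fundamental group, and $\Gamma_1$ an open normal pro-$\ell$ subgroup. Let $D$ be a closed analytic polydisc around $z$, and $\overline D$ its base change to the completion of $\overline K$. If $D$ is small, the cover with group $\Gamma/\Gamma_1$ splits over $\overline D$. The units of $\overline D$ are $\ell$-th powers and its Picard group is trivial. So $\overline D$ has no non-trivial connected Galois \'etale cover of $\ell$-power degree. The whole $\Gamma$-torsor is therefore trivial over $\overline D$. Its sections identify the fibres at $z$ and at any $z'\in D(K)$, compatibly with the Galois actions and the markings.

Suppose now that $\ell=p$. By \cite{Ke1}, after shrinking around the image of $z$, we may assume that $X_0$ is finite \'etale over an affine space with coordinates $x_1,\dots,x_d$. Let $A$ be the corresponding finite \'etale algebra over $W(\Fq)[x_1,\dots,x_d]^\dagger$. An object of $\langle\calE_0\rangle$ gives a module $\calM$ with connection, which is finite projective over the overconvergent functions on the closed unit polydisc. For small $s\geq0$, the Gauss norms of radius $e^s$ give norms $|\cdot|_s$ on $\calM$ that are log-convex in $s$.

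Let $m$ be one of finitely many generators of $\calM$. The convergence of the isocrystal gives $|\partial^Im/I!|_0=O(e^{\varepsilon|I|})$ for every $\varepsilon>0$. At a fixed $s_0>0$ the growth is at most exponential. By convexity, there is a constant $b$ such that, for every small $s>0$,
$$|\partial^Im/I!|_s=O(e^{bs|I|}).$$
By the Leibniz rule, this estimate passes with the same $b$ to all elements of $\calM$, to tensor products and to subquotients. Hence one $b$ works for the whole category $\langle\calE_0\rangle$.

Write $K=k((t))$. Lift $z$ to a homomorphism $\tilde z$ from $A$ to the integral Robba ring, with $\tilde z(x_i)\in t^{-c}W(k)[[t]]$ for some $c>0$. Take $n>bc$ and $h\in(t^nW(k)[[t]])^d$. On the circle $|t|=e^{-u}$, with $u>0$ small, the terms of the Taylor series
$$\sum_Ih^I\,\tilde z^*(\partial^Im/I!)$$
are $O(e^{(bc-n)u|I|})$. So the series converges over the Robba ring. Applied to $A$, it defines a lift $\tilde z_h$ of a point $z_h\in X_0(K)$, and these points fill a neighbourhood of $z$. Applied to all $\calM$, it defines a horizontal tensor isomorphism $\tilde z_h^*\simeq\tilde z^*$.

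This isomorphism respects the Frobenius structures. Indeed, let $\sigma$ and $\Phi$ be the Frobenius lifts given by $t\mapsto t^q$ and $x_i\mapsto x_i^q$. The Frobenius structure on $\tilde z^*\calM$ is defined by the Taylor isomorphism between $\sigma\tilde z$ and $\tilde z\Phi$. For small $u$, the coordinates of the four lifts $\sigma\tilde z$, $\tilde z\Phi$, $\sigma\tilde z_h$, $\tilde z_h\Phi$ have norm at most $e^{qcu}$, and their differences have norm at most $e^{-qnu}$. All the Taylor isomorphisms between them therefore converge, and the compatibility is their cocycle relation.

Finally, on the algebra that defines $X'_0$, our series reduces modulo $p$ to the Taylor expansion at the marking of $z$. So the isomorphism respects the markings.
\end{proof}

\subsection{Restriction to curves}

\begin{proof}[Proof of Theorem \ref{matching:t}]
Let $\calE_0,\calE_0'$ be the two objects, with monodromy groups $G,G'$. Passing to \'etale companions, we see that their irreducible summands are compatible in pairs. By Remark \ref{matching:r}, we may assume that all these summands have finite order determinant. Then there is a compatible semi-simple \'etale lisse sheaf $\calV_0$. Let $\Gamma$ be the compact image of the fundamental group for $\calV_0$. It is an $\ell$-adic Lie group, so its Frattini quotient is finite.

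For a finite set $\mathcal S$ of local points, let $\Psi(\mathcal S)$ be the set of linear isomorphisms $V\to V'$ that carry $G$ onto $G'$ and match the parameters at the points of $\mathcal S$ up to $G'^\circ$-conjugacy. This set is constructible. If it is non-empty, it is a coset of a subgroup of $\GL(V)$, hence closed. By noetherianity, it is enough to show that every $\Psi(\mathcal S)$ is non-empty.

Choose closed points $y$ of $X_0$, with coprime degrees, whose Frobenii meet all conjugacy classes of the Frattini quotient of $\Gamma$. Add to $\mathcal S$ the constant points $\Spec\kappa(y)((t))\to X_0$. Let $K_z$ be the field of $z\in\mathcal S$. Choose a function field in one variable over $\Fq$ with distinct places whose completions are $\Fq$-isomorphic to the $K_z$. By Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{MB}, it has a finite extension $F$, totally split at these places, with a point in $X_0(F)$ that lies in prescribed neighbourhoods of the points $z\in X_0(K_z)$. Spreading out, we obtain a morphism $f:C_0\to X_0$ from a smooth curve.

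The conditions at the points $y$ ensure that $C_0$ is geometrically connected. They also ensure that the image of its fundamental group meets all conjugacy classes of the Frattini quotient. A proper subgroup of a finite group misses some conjugacy class, so this image is $\Gamma$. Thus $f^*$ preserves the monodromy group of $\calV_0$. By \S\ref{companions:p}, it also preserves $G$ and $G'$, and the common cover $X_0'$ stays connected over $C_0$.

By Lemma \ref{constancy:l}, if the neighbourhoods are small, each $z\in\mathcal S$ has the same parameters, for both $\calE_0$ and $\calE_0'$, as a suitably marked local point of $C_0$. A matching between $f^*\calE_0$ and $f^*\calE_0'$ exists by Corollary \ref{curves:c}. It gives an element of $\Psi(\mathcal S)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main:t}]
Fix $\overline E\subseteq\C$. For every $\lambda$ and every embedding $\overline E\hookrightarrow\overline E_\lambda$, choose an $\overline E$-isomorphism $\overline E_\lambda\simeq\C$. We obtain compatible complex coefficient objects. Fix one of them, attached to a place $\mu$. Its monodromy group is reductive, so the group and its tautological representation have a model $(G,\rho)$ over $\overline E$.

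Apply Theorem \ref{matching:t} to $\calE_{\mu,0}$ with two different choices of $\overline E_\mu\simeq\C$. It shows that the character of each local Weil representation is fixed by $\Aut(\C/\overline E)$. By Lemma \ref{finite:l}, the $G^\circ$-class of $\WD_z(\calE_{\mu,0})$ has a finite orbit under $\Aut(\C/\overline E)$. This class is therefore defined over $\overline E$, and it contains an $\overline E$-point $\WD_z$. Theorem \ref{matching:t} now gives isomorphisms $\varphi_\lambda$ that satisfy (i) and (iii).

Enlarge $E$ so that $(G,\rho)$ is defined over $E$, the group $G^\circ$ is split, and every $G(\calE_{\lambda,0},x)^\circ$ is defined and split over $E_\lambda$. The last condition can be met by \cite[Theorem 1.2.1]{DA}. After conjugation by an element of the neutral component, $\varphi_\lambda$ sends an $E_\lambda$-rational pinning to an $E_\lambda$-rational pinning. It then satisfies (ii), and (i) and (iii) are unaffected.
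\end{proof}

\begin{proof}[Proof of Corollary \ref{drinfeld:c}]
The quotients of finite type of the two completions are the monodromy groups $G,G'$ of pairs of compatible semi-simple objects whose irreducible summands have finite order determinant. For such a pair, consider the isomorphisms $G\to G'$ that match all local parameters, modulo $G'^\circ$-conjugacy. This set is non-empty by Theorem \ref{matching:t}, and finite because $G$ is semi-simple.

Each of these isomorphisms sends every representation to the compatible one, so the sets form a projective system. By \cite[Proposition 2.3.2]{Dri}, an element of the limit is an isomorphism of the completions, up to conjugation by the neutral component. It respects the Frobenius classes, and hence also the maps to the \'etale fundamental group. Drinfeld's isomorphism is the only one with these properties, by \cite[Theorem 1.4.1 and \S7]{Dri}.
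\end{proof}

\appendix
\section{Lefschetz modules and closed orbits}

\subsection{Lefschetz modules with a differential}
Vector spaces are finite-dimensional over a field of characteristic $0$. No positivity is assumed in this subsection.

\begin{lemm}\label{a-square:l}
Let $M$ be an $\sltwo$-module with raising operator $\eta$. Let $\xi$ be an operator of weight $2$ that commutes with $\eta$, with $\xi^2=0$. Suppose that $\eta$ satisfies HL around $1$ on $\Img\xi$, and around $0$ on $\Ker\xi/\Img\xi$. Then $\xi\Lambda_\eta$ is bijective on $\Img\xi$.
\end{lemm}
\begin{proof}
The kernel of $\xi\Lambda_\eta$ on $\Img\xi$ is graded and stable under $\eta$. If it is non-zero, it contains a vector $\eta^az$, with $z\neq0$ a lowest weight vector of $M$ of weight $-a$.

We claim that $z\in\Img\xi$. This is clear if $a=0$. If $a>0$, then $\Lambda_\eta\eta^az$ is a non-zero multiple of $\eta^{a-1}z$, so $\eta^{a-1}\xi z=0$. Since $\xi z$ has weight $2-a$, the first hypothesis gives $\xi z=0$. Since $\eta^az\in\Img\xi$, the second hypothesis gives the claim.

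Now $\eta^{a+1}z=0$, whereas $\eta^{a+1}$ is injective on the part of weight $-a$ of $\Img\xi$. This is a contradiction.
\end{proof}

\subsubsection{}
Let $\sE$ be a module over $\fs=\sltwo\times\sltwo$, with raising operators $N$ and $L$. Let $d$ be an operator of weight $(1,1)$ that commutes with $N$ and $L$, with $d^2=0$. After shifting its second grading by $1$, the subspace $L\sE$ is an object of the same kind.

The $\fs$-module $D\subseteq\End(\sE)$ generated by $d$ is a quotient of $S_1\boxtimes S_1$. The symmetric square of the latter is $(S_2\boxtimes S_2)\oplus\mathbf 1$, and the anticommutator vanishes on the first summand because $d^2=0$. Hence all anticommutators of elements of $D$ are multiples of the \textit{Laplacian}
$$\square=dd^*+d^*d,\qquad d^*=[\Lambda_N,[\Lambda_L,d]],$$
which commutes with $\fs$ and with $d$.

\begin{prop}\label{a-laplace:p}
Suppose that, for every $j\geq0$, both $N$ and $L$ satisfy HL on $H(L^j\sE,d)$. Then $\sE=\Ker\square\oplus\Img\square$, the differential vanishes on $\Ker\square$, and $\Img\square$ is acyclic.
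\end{prop}
\begin{proof}
Let $Q$ be the generalized kernel of $\square$. On its canonical complement $\square$ is invertible, so this complement is acyclic. It suffices to prove that $d=0$ on $Q$. A product of five elements of $D$ is divisible by $\square$. So the spaces $D^kQ$ form a finite filtration of $Q$ by $\fs$-submodules, and $d$ sends each step into the next.

We prove by induction on the dimension that $d=0$ on any module $Q$ that has such a filtration and satisfies the hypothesis. Both properties pass to $LQ$. By induction, $dL=Ld=0$ on $Q$.

Let $Q_j$ be the space of lowest weight vectors of weight $-j$ for the second $\sltwo$. The image of $d$ lies in $\Ker L$, which has non-negative weights. So $Q$ is the direct sum of a part where $d=0$ and of a complex
$$Q_1\xrightarrow{\ d_1\ }Q_0\xrightarrow{\ Ld_2\ }LQ_1,$$
where $d_2=\Lambda_Ld:Q_0\to Q_1$. Since $L$ satisfies HL on cohomology, $Q_1=\Ker d_1\oplus\Img d_2$.

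The operator $\xi=d_1d_2$ on $Q_0$ thus has square zero, kernel $\Ker d_2$, and image $\Img d_1\simeq Q_1/\Ker d_1$. The spaces $\Ker d_1$ and $\Ker\xi/\Img\xi$ are summands of the cohomology, so $N$ satisfies HL on them. It follows that $N$ satisfies HL around $1$ on $\Img\xi$. By Lemma \ref{a-square:l}, $\xi\Lambda_N$ is bijective on $\Img\xi$. But this operator is nilpotent, because of the filtration. Hence $\xi=0$, and then $d_1=0$ and $d_2=0$.
\end{proof}

\subsection{Closed orbits}\label{a-orbits:ss}
Let $V$ be a complex vector space and $H\subseteq\GL(V)$ a reductive subgroup. Consider a family $(u_a)$ of endomorphisms $u_a\in\End(V^{\otimes k_a})$. We call it \textit{self-adjoint} for $H$ if, for some hermitian form on $V$, the group $H$ and the span of the $u_a$ in each $\End(V^{\otimes k})$ are stable under adjunction.

\begin{lemm}\label{a-orbits:l}
Let $(u_a)$ and $(u'_a)$ be two families with the same indices and degrees, both self-adjoint for $H$. If all $H$-invariant polynomials take the same value on them, they are conjugate under $H$.
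\end{lemm}
\begin{proof}
By noetherianity, it suffices to treat finite subfamilies. We may enlarge a finite subfamily so that, for both families, it spans the same space as the whole family in each degree that it involves. A linear change of coordinates among the members then turns it into a tuple of self-adjoint operators. A self-adjoint operator has minimal Hilbert--Schmidt norm in its conjugacy class. By the Kempf--Ness theorem \cite{KN}, the $H$-orbit of the tuple is closed. Invariant polynomials separate closed orbits.
\end{proof}

\end{document}
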